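\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\M{\mathcal M}
\def\K{\mathcal K}
\def\cS{\mathcal S}
\def\Si{\Sigma}
\def\p{\partial}
\def\ep{\varepsilon}
\def\reg{\operatorname{reg}}

\begin{document}

\title[Singularities at infinite time]
{Singularities of mean convex mean curvature flows at infinite time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A mean convex mean curvature flow in an $n$-dimensional Riemannian manifold vanishes or
converges to a minimal hypersurface $M_\infty$, which may be singular if $n\ge8$. We show that
every blow-up limit of the flow, including those taken along times tending to infinity, has
multiplicity one, and that it is flat, of convex type, or asymptotic to a stable minimal cone.
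We also prove curvature and convexity estimates whose constants do not depend on time.
Earlier results of this kind required a bounded time interval or a smooth $M_\infty$.
\end{abstract}
\maketitle

\section{Introduction}

In Euclidean space a closed mean convex hypersurface disappears in finite time under mean
curvature flow. In a Riemannian manifold it may survive forever, and its curvature can then
become unbounded as $t\to\infty$ as well as at finite times.

The finite times are well understood. Let $\kappa_1$ be the least principal curvature and $H$
the mean curvature. A singular point has \emph{convex type} if its tangent flows are shrinking
round spheres or cylinders of multiplicity one, and $\liminf\kappa_1/H\ge0$ along regular
points approaching it. Huisken--Sinestrari \cite{HS} proved the convexity estimate up to the
first singular time. White \cite{W00,W03,W15} showed that all singularities have convex type
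in Euclidean space and in manifolds of dimension at most seven; see also \cite{A,HK}. Finer
results on the Euclidean singular set are in \cite{CHN,CM16,DHS,FHW}.

In a manifold of dimension $n$, White \cite{W00} showed that the flow converges to a stable
minimal hypersurface $M_\infty$, possibly empty, with singular set of dimension at most $n-8$.
Ding \cite{D} proved that all singularities have convex type if $M_\infty$ is smooth.
Haslhofer--Hershkovits \cite{HH} removed this hypothesis by means of an estimate
$|A|\le Ce^{Ct}H$. Their estimate degenerates as $t\to\infty$, so it does not describe how
the flow approaches a singular $M_\infty$. That is the subject of this paper.

Let $M_t=\p K_t$ be the flow. A \emph{limit flow} is a limit of its parabolic rescalings by
factors $\rho_i^{-1}\to\infty$ about points $X_i=(x_i,t_i)$, where $x_i\in M_{t_i}$ and
$\inf t_i>0$. We allow $t_i\to\infty$. A \emph{blow-down} of a limit flow is a tangent flow
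at $t=-\infty$. The \emph{regularity scale} $r(X)$ at $X=(x,t)$ is the supremum of the
$\rho\le\rho_0$ such that the flow is smooth with $|A|\le1/\rho$ in
$B_\rho(x)\times(t-\rho^2,t+\rho^2)$. Here $\rho_0$ is a small fixed constant, and $r=0$ at
singular points. Put
$$\delta(t)=\inf\{H(y,s):\ t-1\le s\le t,\ (y,s)\text{ regular}\},\qquad
\gamma_n=\frac{n-3}2-\sqrt{\frac{(n-3)^2}4-(n-2)}.$$
For $n\ge8$ we have $1<\gamma_n\le2$. The flow may approach a part of $M_\infty$ from both
sides. We treat the two sides separately, by passing to a double cover described in Section 2.
Limit flows and $r$ are understood in this way.

\begin{theorem}\label{main}
Let $K_t$ be the level set flow of a compact smooth domain whose boundary has $H>0$, in a
complete Riemannian manifold $\Si$ of dimension $n\ge8$.
\begin{enumerate}
\item Every limit flow has multiplicity one and is smooth outside a closed set of parabolic
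Hausdorff dimension at most $n-2$. It is of exactly one of the following kinds.
\begin{itemize}
\item \emph{Flat:} it is a static hyperplane.
\item \emph{Convex type:} $\kappa_1\ge0$ at its regular points, and every blow-down is a
shrinking round sphere or cylinder.
\item \emph{Conical type:} every blow-down is, for $t<0$, a static non-flat stable minimal
cone with singular set of dimension at most $n-8$.
\end{itemize}
\item Let $1<\beta<\gamma_n$ and $\ep>0$. There are constants $C$ and $C_\ep$, independent
of time, such that at all regular points with $t\ge1$
\begin{align}
|A|\le\frac1r&\le CH+C\Big(\frac H{\delta(t)}\Big)^{1/\beta},\label{curv}\\
\kappa_1&\ge-\ep H-C_\ep\Big(\frac H{\delta(t)}\Big)^{1/\beta}.\label{conv}
\end{align}
\end{enumerate}
\end{theorem}

Since $\beta>1$, the error terms are negligible where $H\gg\delta(t)^{-1/(\beta-1)}$. Above
this threshold the Euclidean estimates therefore hold with fixed constants for all time. On
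bounded time intervals we recover the convex type theorems of \cite{D,HH}, which we do not use.

We derive three corollaries. The singular points of all times together form a set of
Minkowski dimension at most $n-2$ (Corollary \ref{size}). If $n\le9$, then outside a set of
times of finite measure $M_t$ is smooth and asymptotically minimal at its own regularity scale
(Corollary \ref{nine}). Finally, Ding's hypothesis that $M_\infty$ is smooth is equivalent to
the absence of limit flows of conical type, and to the usual convexity estimate holding for
all time (Corollary \ref{equiv}). We do not classify the flows of conical type, and we do not
address whether the number of singular times is finite.

The proof starts from the local results of White \cite{W00} and has two main steps. First we
show that a thin part of $K_t$ at a small scale forces an equally thin part at a larger
scale. This excludes multiplicity two. The idea of viewing the gap between two sheets as a
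Jacobi field comes from Simon \cite{S87} and White \cite{W00}. Then we show that, through
scales $\rho$ at which the flow is nearly static and not flat, $H$ grows at least like
$\rho^{-\beta}$ as $\rho$ decreases. This adapts the decay estimates for positive Jacobi
fields of Simon \cite{S08}, Wang \cite{Wa} and Chodosh--Mantoulidis--Schulze \cite{CMS},
where the exponent $\gamma_n$ also occurs.

\section{Limit flows at infinite time}

Changing $\Si$ outside $K_0$, we assume that $\Si$ is closed. Multiplying the metric by a
large constant, we assume that the flow is smooth for $t\le3$. It then suffices to consider
points with $t\ge1$. Dimensions of subsets of spacetime are parabolic Hausdorff dimensions.
Put $K_\infty=\bigcap_tK_t$ and $M_\infty=\p K_\infty$. We use the following results of
White \cite{W00}.

\smallskip
\noindent(W1) If $t'>t$, then $K_{t'}\subset\operatorname{int}K_t$. Each
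$x\in K_0\setminus K_\infty$ lies on exactly one $M_t$, and its arrival time $t=v(x)$ is
locally Lipschitz. In particular $\delta(t)>0$. The $M_t$ form a Brakke flow of multiplicity
one, smooth outside a closed set of dimension at most $n-2$. Each $K_t$ minimizes perimeter
among the sets between $K_t$ and $K_0$. In particular the area ratios are uniformly bounded.

\smallskip
\noindent(W2) $M_\infty$ is a smooth minimal hypersurface outside a closed set of dimension
at most $n-8$. Near a regular point $M_t$ converges to it smoothly. There are two sheets if
$K_\infty$ has no interior near the point, and one sheet otherwise.

\smallskip
We first remove the two-sheeted case. Let $\Gamma$ be the closure of the two-sheeted part of
$M_\infty$. It is a cycle mod $2$, so it determines a double cover $\pi:\widetilde\Si\to\Si$.
The complement of $\pi^{-1}(\Gamma)$ consists of two disjoint open sets $U_\pm$, each mapped
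bijectively onto $\Si\setminus\Gamma$, which lie on opposite sides of $\pi^{-1}(\Gamma)$ at
its regular points. Since $\Gamma\subset\operatorname{int}K_t$, the boundary of
$\pi^{-1}(K_t)\cup U_-$ is the copy of $M_t$ in $U_+$. These sets form a mean convex level
set flow in $\widetilde\Si$, and we replace $K_t$ by it. Thus
\begin{equation}\label{one}
\text{no nonempty relatively open subset of $K_\infty$ is a smooth hypersurface.}
\end{equation}

Let $Y=(y,s)$ be a point of the flow with $s\ge1$, and let $\rho\le\rho_0$. Take normal
coordinates at $y$ and rescale parabolically about $Y$ by $\rho^{-1}$. We call $(Y,\rho)$
\emph{two-sheeted} if, for some choice of coordinates, the rescaled sets meet
$B_1^{n-1}\times(-1,1)$ in $\{u_-\le x_n\le u_+\}$ for $|t|<1$, where $u_-<u_+$ are smooth
with $C^2$ norm at most $1/10$. We call it \emph{$\tau$-thin} if also
$(u_+-u_-)(0,0)\le\tau$. We take $\rho_0\le1/2$ much smaller than the injectivity radius, and
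so small that no pair with $s\le2$ is two-sheeted.

A tangent flow is \emph{planar} if it is a fixed hyperplane for $t<0$. It is then either
static or disappears at some time. We also use the following results from \cite{W00}.

\smallskip
\noindent(W3) Every sequence of rescalings has a subsequence converging, as sets and as
integral Brakke flows, to a limit flow. The sets $K'_t$ of the limit decrease in $t$, and the
support $\M'$ of the Brakke flow is the boundary of their spacetime track $\K'$. Limits of
rescalings of limit flows are limit flows.

\smallskip
\noindent(W4) The set $\cS'$ of points of $\M'$ with no planar tangent flow has dimension at
most $n-2$.

\smallskip
\noindent(W5) A planar tangent flow at $Y\in\M'$ has multiplicity one or two. In the first
case $Y$ is regular, and the convergence near $Y$ is smooth with one sheet. If the plane is
static of multiplicity two, the sheeting theorem applies. It gives $a>0$, depending only on
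$\M'$ and $Y$, such that $(Y_i,a\rho_i)$ is two-sheeted for large $i$ whenever the $Y_i$ are
points of the flow whose rescalings tend to $Y$.

\smallskip
Here (W4) follows from the stratification theorem \cite{W97}, because the minimizing property
excludes non-planar unions of half-hyperplanes. The proofs of (W3)--(W5) are local. They use
the flow equation and the nesting and minimizing properties of the rescaled sets, and do not
need the $t_i$ to be bounded. The case $t_i\to\infty$ is the one that underlies (W2).

We need a mean value inequality across small singular sets.

\begin{lemma}\label{mean}
Let $N_t$, $t_0-s\le t\le t_0$, be a smooth mean curvature flow of hypersurfaces in $\R^n$,
or in $\Si$ with $s\le1$. Suppose that its area ratios are bounded, that $\iint H^2<\infty$,
and that its track is properly embedded in the complement of a closed set $Z$ of dimension at
most $n-2$. Let $u\ge0$ satisfy $(\p_t-\Delta)u\ge0$, and let $u(x_0,t_0)\le h$ with $h>0$.
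Then
$$\mathcal H^{n-1}\big(N_{t_0-s}\cap B_{C\sqrt s}(x_0)\cap\{u\le2h\}\big)\ge
C^{-1}s^{(n-1)/2},$$
where $C$ depends only on the ambient space and the bound on the area ratios.
\end{lemma}

\begin{proof}
Embed the ambient space isometrically in a Euclidean space. Let $\Phi$ be the
$(n-1)$-dimensional backward heat kernel centered at $(x_0,t_0)$. The function
$f=(1-u/2h)_+$ satisfies $(\p_t-\Delta)f^2\le-2|\nabla f|^2$. Let $0\le\zeta\le1$ be a
compactly supported Lipschitz function which vanishes near $Z$ and equals one near
$(x_0,t_0)$. Huisken's monotonicity formula \cite{H} and the Cauchy--Schwarz inequality give
$$\frac d{dt}\int f^2\zeta^2\Phi\le C_0\int f^2\zeta^2\Phi
+C\int\Big((|\nabla\zeta|^2+|\p_t\zeta|)\Phi+|\nabla\zeta||\nabla\Phi|\Big),$$
where $\p_t$ is the derivative along the flow and $C_0=0$ in $\R^n$. A cutoff at a large
distance contributes an arbitrarily small error. Cover the remaining compact part of $Z$ by
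finitely many parabolic balls of radii $r_j$, with $\omega=\sum r_j^{n-1}$ small, and use the
minimum of the usual cutoffs for these balls. Since $\Phi$ and $\nabla\Phi$ are bounded near
$Z$, the resulting error has time integral $O(\omega+\omega^{1/2})$. The second term accounts
for the contribution of $H$ to $\p_t\zeta$. Letting $\omega\to0$, we get
$\int_{N_{t_0-s}}f^2\Phi\ge e^{-C_0s}/4$. By the area bound, at most half of this lower bound
comes from outside $B_{C\sqrt s}(x_0)$ if $C$ is large. The lemma follows.
\end{proof}

\begin{lemma}\label{mult}
No limit flow has a planar tangent flow of multiplicity two.
\end{lemma}

\begin{proof}
Otherwise a static plane of multiplicity two is a limit flow. By (W5) there are then
$\tau$-thin pairs for every $\tau>0$. Let $\rho(\tau)$ be the supremum of their scales.

We will use the following observation. Suppose that a sequence of two-sheeted pairs has limits
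$u_-\le u_+$ which touch at $(0,0)$. By the strong maximum principle they agree for $t\le0$.
Since $u_+$ is nonincreasing and $u_-$ is nondecreasing in $t$, they describe one static
minimal hypersurface for $|t|<1$.

\emph{Step 1.} We claim that $\rho(\tau)\to0$ as $\tau\to0$. If not, apply the observation
to $\tau_i$-thin pairs with $\tau_i\to0$ and scales bounded below. If their times tend to
infinity, we contradict \eqref{one}. If their times stay bounded, some $K_t$ has no interior
near a point of a later $K_{t'}$, which contradicts (W1).

Now take $\tau_i\to0$ and $\tau_i$-thin pairs $(Y_i,\rho_i)$ with $\rho_i\ge\rho(\tau_i)/2$.
Let $\K'$ be a limit of the corresponding rescalings. We will find $\tau_i$-thin pairs at
scales much larger than $\rho_i$, which is a contradiction.

\emph{Step 2.} Call $(p,s)$ \emph{doubled} if, near $(p,s)$, $\K'$ is the product of a time
interval with a smooth minimal hypersurface $N$ through $p$. This is an open condition on
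$\M'$. By (W5), a doubled point has density two and the convergence near it is smooth with
two sheets. By the observation, $(0,s)$ is doubled for $|s|<1$, and $0\in K'_1$. For
$p\in K'_1$ and $s<1$ we claim:
\begin{enumerate}
\item[(a)] If $(p,s)$ is doubled, then $N\subset K'_1$ near $p$, and $(p,s')$ is doubled for
$s\le s'<1$.
\item[(b)] If $(p,s)\notin\cS'$ is a limit of doubled points, then it is doubled.
\end{enumerate}

For (a), take $N$ connected. At later times the flow is contained in $N$ near $p$. For almost
every $s'$ its mean curvature is normal to $N$, so its multiplicity is constant on $N$ by the
constancy theorem. If this constant were zero for some $s'<1$, then $p$ would leave $\M'$, and
hence $\K'$, just after $s'$. This is impossible because $p\in K'_1$, and (a) follows.

For (b), there is a planar tangent flow at $(p,s)$. Its multiplicity is two by upper
semicontinuity of the density, and it does not disappear because $p\in K'_1$. So (W5) applies.
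The two limiting sheets touch at $(p,s)$, and the observation proves (b).

Let $D$ be the set of $p\in K'_1$ such that $(p,s)$ is doubled for some $s<1$, and let $s(p)$
be the infimum of these $s$. By (a), $D$ is a smooth hypersurface. If $s(p)>-\infty$, then
$(p,s(p))$ is not doubled, so it lies in $\cS'$ by (b). By (W4), the points with
$s(p)=-\infty$ are therefore dense in $D$. Hence every point of $\overline D\times(-\infty,1)$
is a limit of doubled points. For an integer $L\ge2$ put
$$Z_L=\{p\in\overline D:\ (p,-2L^2)\text{ is not doubled}\}.$$
This set is closed. By (a) and (b), $Z_L\times(-\infty,-2L^2]\subset\cS'$. So $Z_L\times\R$
has dimension at most $n-2$.

\emph{Step 3.} Fix $p_0\in D$ close to $0$ with $s(p_0)=-\infty$. Let $N_L$ be the component
of $\overline D\setminus Z_L$ containing $p_0$. All points of $N_L\times[-2L^2,0]$ are
doubled. Over compact subsets, the gap $g_i>0$ between the two sheets of the rescaled flows
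solves a linear parabolic equation whose coefficients converge to those of
$\p_t-\Delta-|A|^2$. By the Harnack inequality, $g_i(p_0,t)\le C_1\tau_i$ for
$-3/4\le t\le-1/2$, with $C_1$ independent of $i$ and $L$. Applying it again and passing to a
diagonal subsequence, we find that $g_i/\tau_i$ converges on each $N_L\times(-2L^2,-1/2)$ to
a function $u\ge0$ with $(\p_t-\Delta)u=|A|^2u$. By Lemma \ref{mean}, the set
$$G_L=\{p\in N_L:\ |p|\le CL,\ u(p,-L^2)\le2C_1\}$$
has area at least $L^{n-1}/C$.

Choose $L_k\to\infty$ so that the rescalings of $\K'$ by $L_k^{-1}$ converge to a limit flow
$\K''$, and $G_{L_k}/L_k$ converges in Hausdorff distance to a compact set $G$. The area
ratios are bounded, so $\mathcal H^{n-1}(G)>0$. By (W4) there is $q\in G$ such that $\K''$
has a planar tangent flow at $(q,-1)$. This plane has multiplicity two by upper
semicontinuity of the density. It is static because $G_L\subset K'_1$ implies $q\in K''_0$.
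Let $a$ be the constant given by (W5) at this point.

Take $q_k\in G_{L_k}$ with $q_k/L_k\to q$. Choose $i=i(k)$ large, and choose points $Y'_k$
of the original flow whose rescalings by $\rho_i^{-1}$ are very close to $(q_k,-L_k^2)$. We
can arrange that $L_k\rho_i\to0$, that the rescalings about $Y_i$ by $(L_k\rho_i)^{-1}$
converge to $\K''$, and that the gap at $Y'_k$ is at most $3C_1\tau_i\rho_i$. By (W5), the
pair $(Y'_k,aL_k\rho_i)$ is two-sheeted for large $k$. It is thus $C\tau_i/(aL_k)$-thin, and
so $\tau_i$-thin for large $k$. But its scale exceeds $2\rho_i\ge\rho(\tau_i)$.
\end{proof}

By (W4), (W5) and Lemma \ref{mult}, every limit flow is smooth with multiplicity one outside
the closed set $\cS'$, and the convergence is smooth there. For limit flows we define $r$
without the bound $\rho_0$. A limit of flows with locally bounded curvature has only planar
tangent flows, so it is regular. It follows that $r$ is continuous under convergence to a
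limit flow.

\begin{lemma}\label{down}
Let $S$ be the time $-1$ slice of a blow-down of a limit flow. Then $\reg S$ is connected.
Either $H>0$ on $\reg S$, or $S$ is a stable minimal cone with singular set of dimension at
most $n-8$. If $S$ is a hyperplane, the limit flow is flat.
\end{lemma}

\begin{proof}
By the monotonicity formula the blow-down is $\sqrt{-t}\,S$ for $t<0$. By (W4), the singular
set of $S$ has dimension at most $n-4$. So each component of $\reg S$ is a stationary
varifold for the Gaussian metric. The supports of two such varifolds meet, by the Frankel
property of shrinkers \cite[Appendix C]{CCMS}. They cannot meet only in an
$\mathcal H^{n-3}$-null set, by Ilmanen's maximum principle \cite[Theorem A]{I}. Hence
$\reg S$ is connected.

By the strong maximum principle, $H>0$ or $H\equiv0$ on $\reg S$. In the second case $S$ is a
cone. Outward variations of $\reg S$ do not decrease area, by (W1) and smooth convergence. So
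$S$ is stable, and the dimension bound follows from Schoen--Simon \cite{SS}. If $S$ is a
hyperplane, all Gaussian density ratios of the limit flow equal one, so it is flat.
\end{proof}

For a point $X=(x,t)$ of the flow with $t\ge1$, and $\rho\le\rho_0$, define
$$m(X,\rho)=\inf\{H(Y):\ Y\in B_\rho(x)\times[t-\rho^2,t]\text{ is regular}\}.$$
This is nonincreasing in $\rho$, and $m(X,\rho)\ge\delta(t)$.

\begin{lemma}\label{slow}
There is a constant $C_2$ with the following property. If the rescalings about $X_i$ by
$\rho_i^{-1}$ converge to a limit flow, then along a subsequence there are regular points
$Y_i$ with $H(Y_i)\le C_2\,m(X_i,\rho_i)$ whose rescalings converge to a regular point of the
limit flow at time $-2$.
\end{lemma}

\begin{proof}
We have $(\p_t-\Delta)H=(|A|^2+\mathrm{Ric}(\nu,\nu))H$, so $e^{Ct}H$ is a supersolution of
the heat equation. Apply Lemma \ref{mean} at a point of
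$B_{\rho_i}(x_i)\times[t_i-\rho_i^2,t_i]$ where $H\le2m(X_i,\rho_i)$. We get a subset of
$M_{t_i-2\rho_i^2}$ on which $H\le C_2\,m(X_i,\rho_i)$. After rescaling, it lies in a fixed
ball and its area is bounded below. Since the area ratios are bounded, these sets cannot
accumulate only on $\cS'$.
\end{proof}

\section{Proof of the main theorem}

We begin with a Liouville property of cones.

\begin{lemma}\label{liou}
Let $S$ be a non-flat minimal cone as in Lemma \ref{down}, and let $1\le\alpha<\gamma_n$.
There is no solution $u$ of $\p_tu=\Delta u+|A|^2u$ on $\reg S\times(-\infty,-2)$ such that,
for each compact subset $G$ of the regular part of the link,
$$u(s\omega,t)\ge c_G\big(s+\sqrt{|t|}\big)^{-\alpha}\qquad(s>0,\ \omega\in G)$$
with some $c_G>0$.
\end{lemma}

\begin{proof}
Fix $\gamma\in(\alpha,\gamma_n)$. Then $\lambda=\gamma(n-3-\gamma)<n-2$ and
$d=n-1-2\gamma>2$. The link is a two-sided minimal hypersurface of $\mathbb S^{n-1}$ which is
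not totally geodesic, and its singular set has codimension at least seven. By Zhu's extension
\cite{Z} of Simons' eigenvalue estimate, the top of the Dirichlet spectrum of $\Delta+|A|^2$
on its regular part is at least $n-2$. So this regular part contains a compact smooth domain
$G$ whose first Dirichlet eigenfunction $\psi\ge0$ satisfies
$(\Delta+|A|^2)\psi\ge\lambda\psi$.

Put $U(s,t)=\int_Gu(s\omega,t)\psi(\omega)\,d\omega$ and $W=s^\gamma U$. The boundary term in
Green's formula has the favorable sign because $u>0$. Hence
$$U_t\ge U_{ss}+\frac{n-2}sU_s+\frac\lambda{s^2}U,\qquad
W_t\ge W_{ss}+\frac{d-1}sW_s.$$
For large $L$ we have $W(L,t)\ge b:=cL^{\gamma-\alpha}$ when $-L^2\le t\le-3$. For $\ep>0$
the function
$$b\,\frac{s^2-L^2+2d(t+L^2)}{2dL^2}-\ep s^{2-d}$$
solves the equation corresponding to the inequality for $W$. It lies below $W$ at $s=L$, at
$t=-L^2$, and near $s=0$. By the maximum principle, and letting $\ep\to0$, we get
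$W(1,-3)\ge b/2$. This is impossible as $L\to\infty$.
\end{proof}

From now on fix $\beta\in(1,\gamma_n)$.

\begin{lemma}\label{decay}
There are $\eta>0$ and $\Lambda\ge2$, with $\Lambda\eta\le\rho_0$, such that the following
holds. If $r(X)\le\rho\le\eta$ and $\rho\,m(X,\rho)\le\eta$, then
$$m(X,L\rho)\le L^{-\beta}m(X,\rho)\qquad\text{for some }L\in[2,\Lambda].$$
\end{lemma}

\begin{proof}
Suppose that $(X_i,\rho_i)$ is a counterexample for $\eta=i^{-2}$ and $\Lambda=i$. Let $\K'$
be a limit of the corresponding rescalings. It is not flat, because $r(X_i)\le\rho_i$. Passing
to a subsequence, we may assume that the limits
$$a_j=\lim_{i\to\infty}\frac{m(X_i,2^j\rho_i)}{m(X_i,\rho_i)}\in[2^{-\beta j},1]$$
exist for all $j\ge1$. Fix $\alpha\in(\beta,\gamma_n)$. Since $2^{\alpha j}a_j\to\infty$,
there are $j_k\to\infty$ such that $a_{j_k+j}\ge2^{-\alpha j}a_{j_k}$ for all $j\ge0$. We may
assume that the rescalings of $\K'$ by $2^{-j_k}$ converge to a blow-down, with time $-1$
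slice $S$.

For $i=i(k)$ put $R_k=2^{j_k}\rho_i$ and $h_k=m(X_i,R_k)$. If $i(k)$ grows quickly enough,
then $R_k\to0$, $R_kh_k\to0$, the rescalings about $X_i$ by $R_k^{-1}$ converge to this
blow-down, and
\begin{equation}\label{lower}
m(X_i,2^jR_k)\ge\tfrac12\,2^{-\alpha j}h_k\qquad(0\le j\le k).
\end{equation}
By Lemma \ref{slow} there are points with $H\le C_2h_k$ whose rescalings converge to a regular
point of the blow-down at time $-2$. Since $R_kh_k\to0$, the mean curvature of the blow-down
vanishes there. By Lemma \ref{down}, $S$ is a non-flat cone with connected regular part. By
the Harnack inequality, a subsequence of $H/h_k$ converges smoothly on
$\reg S\times(-\infty,-2)$ to a solution $u$ of $\p_tu=\Delta u+|A|^2u$. By \eqref{lower},
$u\ge c(|x|+\sqrt{|t|})^{-\alpha}$. This contradicts Lemma \ref{liou}.
\end{proof}

Iteration gives our basic estimate. There is $c_1>0$ such that, for all points $X$ with
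$t\ge1$ and all $\rho>0$,
\begin{equation}\label{key}
m(X,\rho)\ge c_1\min\Big\{\frac1\rho,\ \Big(\frac R\rho\Big)^\beta m(X,R)\Big\}
\qquad\text{if }r(X)\le\rho\le R\le\rho_0.
\end{equation}
Indeed, this is clear if $\rho\,m(X,\rho)>\eta$. Otherwise apply Lemma \ref{decay} repeatedly,
as long as the scale is at most $\min\{\eta,R/\Lambda\}$. Its hypothesis is preserved because
$\beta>1$. We end at a scale $\rho_*\le R$ with $\rho_*>\min\{\eta,R/\Lambda\}\ge cR$. Then
$m(X,R)\le m(X,\rho_*)\le(\rho/\rho_*)^\beta m(X,\rho)$, which proves \eqref{key}.
Taking $R=\rho_0$, we get
\begin{equation}\label{key2}
m(X,\rho)\ge c_2\min\{\rho^{-1},\ \delta(t)\rho^{-\beta}\}
\qquad\text{if }r(X)\le\rho\le\rho_0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Estimate \eqref{curv} follows from \eqref{key2} with $\rho=r(X)$. The first assertion of part
(1) was proved after Lemma \ref{mult}.

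Let $\K'$ be a limit flow, obtained from $(X_i,\rho_i)$, which is neither flat nor of conical
type. By Lemma \ref{down} it has a blow-down $\K''$ with $H>0$ on its regular part for $t<0$.
Along a subsequence, choose $R_i\to0$ with $R_i/\rho_i\to\infty$ so that the rescalings about
$X_i$ by $R_i^{-1}$ converge to $\K''$. There is $c>0$ such that, for large $i$,
$$R_i\,m(Y,R_i)\ge c$$
for all points $Y$ of the flow within parabolic distance $(\rho_iR_i)^{1/2}$ of $X_i$.
Otherwise Lemma \ref{slow} would give a regular point of $\K''$ at time $-2$ with $H=0$. Apply
\eqref{key} at these points with $\rho=r(Y)$ and $R=R_i$, and pass to the limit. We find
$C_3$ such that
\begin{equation}\label{pinch}
1/r\le C_3H\qquad\text{at all regular points of }\K'.
\end{equation}
This property is preserved under rescaling and under limits.

On the time $-1$ slice of any blow-down of $\K'$ we have $H\le|x|/2$. So \eqref{pinch} bounds
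$r$ below on bounded parts of its regular set, and the slice is smooth. It is embedded, mean
convex, of Euclidean area growth, and not a hyperplane. By the classification of Huisken
\cite{H} and Colding--Minicozzi \cite{CM12}, it is a round sphere or cylinder.

We show that $\kappa_1\ge0$ by White's argument \cite{W03}. Consider all limit flows which
satisfy \eqref{pinch}, and let $-\mu$ be the infimum of $\kappa_1/H$ over their regular points
with $H>0$. It is finite. Normalize a minimizing sequence so that $H=1$, and hence
$r\ge1/C_3$. Passing to a limit shows that the infimum is attained. Suppose that $\mu>0$. The
endomorphism $B=A+\mu H\,\mathrm{Id}$ is nonnegative, satisfies $(\p_t-\Delta)B=|A|^2B$, and
has a null vector. By Hamilton's strong maximum principle, its kernel is nontrivial and
parallel at slightly earlier times. The sectional curvature of a plane spanned by a vector in
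the kernel and a vector orthogonal to the kernel then vanishes. But the principal curvature on
the kernel is $-\mu H<0$, and some other principal curvature is positive. This contradicts
the Gauss equation. So $\kappa_1\ge0$ wherever $H>0$, and $A=0$ at the other regular points by
\eqref{pinch}. This proves part (1).

Suppose that \eqref{conv} fails. Then there are regular points $X_i$ at which
$$\kappa_1<-\ep H_i-i\,(H_i/\delta_i)^{1/\beta},$$
where $H_i=H(X_i)$ and $\delta_i=\delta(t_i)$. Put $r_i=r(X_i)$. Then
$1/r_i>i(H_i/\delta_i)^{1/\beta}\ge i$, so $r_i\to0$ and $\delta_ir_i^{-\beta}\ge i^\beta H_i$.
For large $i$, \eqref{key2} therefore gives $r_iH_i\ge c_2$, and hence
$\delta_ir_i^{1-\beta}\to\infty$. Using \eqref{key2} again, we get
$m(X_i,Lr_i)\ge c_2/(Lr_i)$ for each fixed $L\ge1$ and large $i$. So a limit of the rescalings
by $r_i^{-1}$ has $H\ge c_2/L$ at the regular points of $B_L\times(-L^2,0)$, for all $L\ge1$.
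Its blow-downs are not static, so it has convex type. But its origin is regular with
$\kappa_1\le-\ep H<0$, a contradiction.
\end{proof}

At a singular point $X$, \eqref{key2} gives $\rho\,m(X,\rho)\ge c_2$ for all small $\rho$. So
the tangent flows at $X$ are not static, and by part (1) they are spheres or cylinders. By
\eqref{curv}, $H\to\infty$ along regular points approaching $X$. Then \eqref{conv} shows that
$X$ has convex type.

For the corollaries we identify $x\in K_1\setminus K_\infty$ with $X=(x,v(x))$. Fix
$\eta_0>0$ smaller than $c_1$, $c_2$ and $c_1/(2C_2)$, and put
$$A_\rho=\{x:\ r(X)\le\rho\},\qquad A'_\rho=\{x\in A_\rho:\ \rho\,m(X,\rho)\le\eta_0\}.$$
The next lemma follows the quantitative stratification of Cheeger--Haslhofer--Naber
\cite{CHN}. To compare points whose arrival times are far apart, we use the nesting of the
$K_t$ in the way that \cite{CMS} uses the disjointness of minimizers.

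\begin{lemma}\label{cover}
For $\ep>0$ and $\rho\le\rho_0$, the set $A_\rho$ is covered by $C_\ep\rho^{2-n-\ep}$ balls
of radius $\rho$, and $A'_\rho$ is covered by $C_\ep\rho^{8-n-\ep}$ such balls.
\end{lemma}

\begin{proof}
Put $d=n-2$ for $A_\rho$ and $d=n-8$ for $A'_\rho$. Let $\Theta(X,R)$ be the Gaussian area at
scale $R$, computed in a Euclidean space containing $\Si$, and multiplied by $e^{CR^2}$ so
that it is monotone. It is bounded for $R\le1$. Fix small $\theta,\omega>0$. Call a scale
$R=\theta^j\ge\rho$ \emph{good} for $x$ if
$$R\le\omega^2,\qquad r(X)\le\omega R,\qquad\Theta(X,R/\omega)-\Theta(X,\omega R)\le\omega.$$
For $x\in A_\rho$, at most $N=N(\theta,\omega)$ of these scales are not good.

We claim that the following holds if $\omega$ is small, depending on $\theta$. Let $F$ be a
subset of $A_\rho$, or of $A'_\rho$, which lies in a ball of radius $R$. If $R$ is good for
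all points of $F$, then in normal coordinates $F$ lies within $\theta R$ of an affine
$d$-plane.

Otherwise take counterexamples $F_k$, $R_k$ with $\omega\to0$, and rescale by $R_k^{-1}$. We
may assume that $F_k$ converges to a compact set $F_\infty$. For each $x$ in a countable dense
subset of $F_\infty$, choose $x_k\in F_k$ converging to $x$. Along a diagonal subsequence, the
rescalings about $(x_k,v(x_k))$ converge. Each limit is self-similar for $t<0$ and singular
at its center. By Theorem \ref{main} it is a sphere, a cylinder or a non-flat cone.

Suppose that one limit is a sphere or cylinder. Its sets $K'_t$ exhaust $\R^n$ as
$t\to-\infty$ and are empty for $t>0$. So all points of $F_k$ have bounded rescaled arrival
times, and they accumulate at singular points of this limit. Thus $F_\infty$ lies on its axis,
which has dimension at most $n-2$. This case does not occur for $A'_\rho$. Indeed, there
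\eqref{key} gives $R_k\,m(X,R_k)\le\eta_0/c_1$. Lemma \ref{slow} then gives a point at time
$-2$ with $H<1/2$, whereas spheres and cylinders have $H\ge1/2$ at that time.

Suppose that all the limits are cones, bounding closed solid cones $x+E_x$. Take two points
$x,y$. After passing to a subsequence and exchanging them if necessary, $v(x_k)\ge v(y_k)$.
The nesting of the $K_t$ gives $x+E_x\subset y+E_y$, and dilation gives $E_x\subset E_y$.
Both boundaries contain $0$, so by \cite[Theorem A]{I} they have a common regular point. By
the maximum principle and connectedness, $E_x=E_y$. Put $e=x-y$. Then $E_x+se\subset E_x$ for
all $s>0$, so $-\langle e,\nu\rangle$ is a nonnegative Jacobi field of degree zero on
$\reg\p E_x$. It cannot be positive, by Lemma \ref{liou} with $\alpha=1$. So it vanishes, and
$\p E_x$ is invariant under translation by $e$. Such vectors form a linear subspace of the
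singular set, of dimension at most $n-8$. In both cases $F_\infty$ lies in a $d$-plane, which
proves the claim.

Let $\theta^J\ge\rho>\theta^{J+1}$. Divide the points into at most $(J+2)^N$ classes according
to which scales are good. Refine a covering of one class from scale $\theta^j$ to scale
$\theta^{j+1}$. Each ball is replaced by at most $C\theta^{-d}$ balls if the scale is good,
and by at most $C\theta^{-n}$ balls otherwise, with $C$ independent of $\theta$. In total we
use at most $C(\theta,\omega)(J+2)^N(C\theta^{-d})^J$ balls. Choosing $\theta$ so that
$C\le\theta^{-\ep/2}$ proves the lemma.
\end{proof}

By Lemma \ref{cover}, $A_\rho$ has volume at most $C_\ep\rho^{2-\ep}$. The volume element of
$K_1\setminus K_\infty$ is $H\,d\mathcal H^{n-1}dt$, so we obtain the following.

\begin{corollary}\label{size}
The set of points of $\Si$ at which the flow is singular at some time has upper Minkowski
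dimension at most $n-2$. For $0\le p<2$,
$$\int_1^\infty\!\!\int_{M_t}H|A|^p\,d\mathcal H^{n-1}dt<\infty.$$
\end{corollary}

\begin{corollary}\label{nine}
If $n\le9$, there is a set $E\subset[1,\infty)$ of finite measure such that $M_t$ is smooth
for $t\notin E$, $t\ge1$, and $\sup_{M_t}rH\to0$ as $t\to\infty$ outside $E$.
\end{corollary}

\begin{proof}
Let $E_\mu$ be the set of times $t\ge1$ at which there is a singular point, or a regular point
with $rH\ge\mu$. It suffices to show that $E_\mu$ has finite measure for each $\mu>0$. One
then takes $E$ to be the union of $E_1$ and the sets $E_{1/k}\cap[T_k,\infty)$, with $T_k$
increasing quickly.

Call $X=(x,t)$ \emph{fast at scale} $\sigma$ if
$$\mathrm{Vol}\big(B_\sigma(x)\cap(K_{t-\sigma^2}\setminus K_{t+\sigma^2})\big)\ge
\mu'\sigma^n.$$
For small $\mu'=\mu'(\mu)>0$ the following hold. A regular point with $rH\ge\mu$ is fast at
all scales in $[r/2,r]$, by the Harnack inequality for $H$. A point with
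$\sigma\,m(X,\sigma)\ge\eta_0$ is fast at scale $\sigma$, by the lower area bound from the
monotonicity formula. In particular, by \eqref{key2}, a singular point is fast at all small
scales.

Let $X$ be singular, or regular with $rH\ge\mu$. Let $\sigma=2^{-j}\rho_0$ be the largest
dyadic scale at which $X$ is fast. Then either $j=0$ or $x\in A'_{2\sigma}$. By Lemma
\ref{cover}, the points with a given $\sigma$ lie in $C\sigma^{-3/2}$ balls of radius
$\sigma$. Fast points whose times differ by more than $2\sigma^2$ sweep out disjoint sets. So
the times of the fast points in one such ball lie in a bounded number of intervals of length
$4\sigma^2$. The measure of $E_\mu$ is therefore at most $C\sum_j2^{-j/2}$.
\end{proof}

\begin{corollary}\label{equiv}
The following are equivalent.
\begin{enumerate}
\item[(a)] $M_\infty$ is smooth or empty.
\item[(b)] No limit flow has conical type.
\item[(c)] For each $\ep>0$ there is $C_\ep$ such that $\kappa_1\ge-\ep H-C_\ep$ at all
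regular points with $t\ge1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Assume (a). By (W2) there is $T$ such that $r$ is bounded below for $t\ge T$, and $\delta$ is
bounded below on $[1,T]$. So \eqref{conv} and Young's inequality give (c). A non-flat limit
flow must come from times $t_i\le T$, and has $r<\infty$ at the origin. By \eqref{key2} it has
$H\ge c_2/L$ on the regular part of $B_L\times(-L^2,0)$ for large $L$. So it does not have
conical type, and (b) holds.

Now let $p$ be a singular point of $M_\infty$. Choose $\rho_i\to0$ so that the dilations of
$M_\infty$ at $p$ converge to a tangent cone. If $t_i\to\infty$ quickly enough, the rescalings
of the flow about points of $M_{t_i}$ nearest to $p$ converge to this static cone. By Theorem
\ref{main} the cone has multiplicity one, so by Allard's theorem it is not flat. Thus (b)
fails. The cone has a regular point with $\kappa_1<0=H$. At the corresponding points of
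$M_{t_i}$ we have $\kappa_1\to-\infty$ and $H/\kappa_1\to0$, so (c) fails too.
\end{proof}

\end{document}
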